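\documentclass[english]{scrartcl}
\usepackage[T1]{fontenc}
\usepackage{lmodern,amsmath,amssymb,amsthm,mathtools,enumitem,hyperref}
\newtheorem{thrm}[equation]{Theorem}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{coro}[equation]{Corollary}
\theoremstyle{remark}
\newtheorem{conj}[equation]{Conjecture}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Diff}{\mathrm{Diff}}
\newcommand{\BDfr}{B\mathrm{Diff}^{\mathrm{fr}}_{\partial}}
\newcommand{\GC}{\mathrm{GC}}
\newcommand{\Conf}{\mathrm{Conf}}
\newcommand{\FM}{\mathtt{FM}}
\newcommand{\en}{\mathtt{e}_d^{\vee}}
\newcommand{\GG}[1]{\mathtt{G}_{#1}}
\newcommand{\BB}{\mathtt{B}}
\newcommand{\Bt}{\widetilde{\mathtt{B}}}
\newcommand{\sG}{\mathsf{G}}
\newcommand{\sU}{\mathsf{U}}
\newcommand{\sV}{\mathsf{V}}
\newcommand{\sE}{\mathsf{E}}
\newcommand{\sK}{\mathsf{K}}
\newcommand{\cH}{\mathcal{H}}
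\newcommand{\cD}{\mathcal{D}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\vol}{\mathrm{vol}}
\DeclareMathOperator{\Map}{Map}
\DeclareMathOperator{\Der}{Der}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Tot}{Tot}
\DeclareMathOperator{\fib}{fib}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator*{\holim}{holim}
\DeclareMathOperator*{\hocolim}{hocolim}

\begin{document}

\title{Graph Homology Is Realized by Diffeomorphisms of Disks}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that, in every dimension $d\ge5$ and every degree $k\ge3$, the homology of Kontsevich's graph complex is a quotient of the $k$th real homotopy group of the classifying space of framed $d$-disk bundles.
There is no restriction on the loop order or on the valence of the graphs.
We deduce lower bounds for the rational homotopy groups of diffeomorphism groups of disks; in even dimensions these bounds grow faster than any exponential.
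The proof uses the Lambrechts--Stanley model of configuration spaces, with its coaction of the cohomology of the little disks operad, to compute embedding calculus in codimension zero.
\end{abstract}

\tableofcontents

\section*{Introduction}

Let $D^d$ be the closed $d$-disk, and let $\Diff_\partial(D^d)$ be its group of diffeomorphisms that are the identity near the boundary.
This group governs the difference between smooth and topological families of $d$-manifolds.
Farrell and Hsiang~\cite{FH78} computed its rational homotopy groups in a range of degrees that is linear in $d$.
Kontsevich~\cite{Kon94} found that graphs enter beyond this range.
He introduced a complex $\GC_d$ of graphs whose vertices are at least trivalent, and attached to each graph cocycle a characteristic class of framed disk bundles.
This raises a basic question: how much of the homology of $\GC_d$ comes from actual bundles?

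The same graphs appear in the real models of configuration spaces of Campos--Willwacher~\cite{CW23} and Idrissi~\cite{Idr19}, through the ``partition function'' of a manifold.
In dimension at least $4$ they have positive degree, so they contribute nothing for a single manifold.
This degree count is a key step in Idrissi's proof that the algebra of Lambrechts--Stanley~\cite{LS08} is a model of the configuration spaces of a simply connected closed manifold.
It leaves open what happens in families.
We prove that families realize all of graph homology.

Let $\BDfr(D^d)$ be the classifying space of smooth $D^d$-bundles with a vertical framing, both standard near the boundary, pointed at the standard framed disk.

\begin{thrm}[Theorem~\ref{thm:main}]\label{thm:intro}
For all $d\ge5$ and $k\ge3$, there is a surjective linear map
\[ \pi_k\bigl(\BDfr(D^d)\bigr)\otimes\R \longrightarrow H_k(\GC_d). \]
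\end{thrm}

\begin{coro}[Corollaries~\ref{cor:bound} and~\ref{cor:growth}]
For $d\ge5$ and $k\ge d-2$, the dimension of $\pi_k(B\Diff_\partial(D^d))\otimes\Q$ is at least that of $H_k(\GC_d)$.
If $d\ge6$ is even, then the sum of these dimensions over $k\le K$ grows faster than any exponential in $K$.
\end{coro}

The map in Theorem~\ref{thm:intro} is the comparison map of embedding calculus with real coefficients.
We expect it to agree with Kontsevich's configuration space integrals, but we do not prove this (Section~\ref{sec:outlook}).

Several parts of graph homology had been realized before.
Watanabe~\cite{Wat09,Wat18} realized the classes of trivalent graphs by surgery.
Botvinnik and Watanabe~\cite{BoW26} extended the surgery construction to vertices of higher valence, in sufficiently large even dimensions.
Kupers--Randal-Williams~\cite{KuR25} and Krannich--Randal-Williams~\cite{KrR21} computed the rational homotopy groups of $B\Diff_\partial(D^d)$ in larger linear ranges and, for even $d$, outside certain bands of degrees.
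On the algebraic side, Fresse--Turchin--Willwacher~\cite{FTW17} showed that graph homology computes the homotopy automorphisms of the rationalized little disks operad.
That all these classes come from diffeomorphisms is part of the conjectural picture described by Randal-Williams~\cite{RW23}.
We know of no earlier result that covers all loop orders and valences in a fixed dimension.

Our approach does not build bundles out of graphs.
Instead, we move a disk into a closed manifold $X$ with many summands $S^2\times S^{d-2}$.
Using the Lambrechts--Stanley model, we show that every graph class supported in the disk becomes zero in the embedding calculus approximation of the diffeomorphism group of $X$.
The class must then come from the embeddings of a piece of $X$ on which embedding calculus converges.
It is therefore realized by diffeomorphisms of the complementary piece, and this piece fits inside a disk.

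Several ideas are borrowed.
The passage from self-embeddings to diffeomorphisms of a disk is due to Weiss~\cite{Wei21}.
Isotopy extension for embedding calculus is due to Knudsen--Kupers~\cite{KnK24}, and its use to move between manifolds with the same tangential $2$-type is due to Krannich--Kupers~\cite{KrK24}.
Our resolution of the Lambrechts--Stanley model follows~\cite{CW23,Idr19}, and the description of its deformations by hairy graphs follows~\cite{FTW20,Wil23}.
The vanishing result of Section~\ref{sec:vanishing} is in the spirit of the work of Felder--Naef--Willwacher~\cite{FNW23} on connected sums of $S^n\times S^n$.
We prove the versions of these results that we need.

\medskip\noindent\emph{Applications.}
For even $d\ge6$, Theorem~\ref{thm:intro} shows that the Grothendieck--Teichm\"uller Lie algebra gives lower bounds for the rational homotopy groups of $B\Diff_\partial(D^d)$.
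By smoothing theory, the theorem also applies to the homeomorphism group of $\R^d$.

\medskip\noindent\emph{Roadmap.}
Section~\ref{sec:background} recalls graph complexes, embedding calculus and the Lambrechts--Stanley model.
In Section~\ref{sec:models} we choose the manifold $X$ and resolve its model.
Section~\ref{sec:hairy} contains the computations with graphs.
In Section~\ref{sec:proof} we relate them to embedding calculus and prove Theorem~\ref{thm:intro}.
Section~\ref{sec:applications} gives the applications, and Section~\ref{sec:outlook} discusses what remains open.
A glossary follows the references.

\section{Background and recollections}\label{sec:background}

We fix $d\ge5$ and work over $\R$.
Commutative differential graded algebras (CDGAs) are $\mathbb Z$-graded.
Limits, fibers and mapping spaces are understood in the homotopical sense.

\subsection{Graph complexes}

Graphs may have loops and multiple edges.
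An edge has degree $d-1$, and reversing it gives the sign $(-1)^d$.
A vertex has degree $-d$, and reordering edges or vertices follows the Koszul rule.
Thus a connected graph with $v$ vertices and loop order (first Betti number) $g$ has degree $(d-1)(g-1)-v$.

Let $\sG=\bigoplus_{g\ge2}\sG_g$ be spanned by the connected graphs whose vertices are at least trivalent.
The differential is the sum of the contractions of the edges that are not loops.
We write $H_k(\GC_d)$ for the dual of $H^k(\sG)$.
Since $v\le 2g-2$, the complex $\sG_g$ lives in degrees at least $(d-3)(g-1)$.

Let $\sU$ be the complex of all connected graphs, in which the edges ending at a univalent vertex are not contracted.
We only use it in positive degrees, where the loop order is at least $2$.
There, the projection $\sU\to\sG$ is a quasi-isomorphism~\cite[Proposition~3.4]{Wil15}.

The following bound is known; see~\cite{Wil15} for even $d$.
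We give a proof that covers both parities.

\begin{lem}\label{lem:bound}
We have $H^k(\sG_g)=0$ for $k>(d-1)(g-1)-g$.
\end{lem}

\begin{proof}
We must show that the cohomology is concentrated in $v\ge g$.
Define $C_{g,n}$ like $\sG_g$, but with $n\ge1$ numbered hairs, which count towards valences and are never contracted.
We let $C_{0,2}$ be spanned by a bare edge.
We claim that $H(C_{g,n})$ is concentrated in $v\ge g+n-2$, and in $v\ge g+n-1$ if $g\ge1$.
For $g=0$ this is the Koszul property of the commutative operad.
We proceed by induction on $g$.

For a finite set $I$, let $\mathcal A(I)$ be the complex of connected graphs with hairs indexed by $I$, one special vertex $*$ of any valence, and $v$ other vertices that are at least trivalent.
Gluing at $*$ makes $\mathcal A$ a commutative algebra in symmetric sequences.
It is free on the graphs that remain connected when the point $*$ is removed, and it is cofibrant because the differential lowers the number of edges.
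Consider the graphs where $*$ is univalent and carries an edge.
Contracting this edge matches them bijectively with the graphs where $*$ is at least bivalent.
Hence $H(\mathcal A)$ has loop order $0$, and the inclusion of the subalgebra of loop order $0$ is a quasi-isomorphism of cofibrant algebras.
It follows that the indecomposables of loop order $g\ge1$ form an acyclic complex.

Filter this complex by the valence $m$ of $*$.
The graded pieces are the $\Sigma_m$-coinvariants of the $C_{g-m+1,\#I+m}$.
By induction, the subcomplex $m\ge2$ has its cohomology in $v\ge g+\#I-1$.
The quotient is $C_{g,\#I+1}$, and the connecting isomorphism lowers $v$ by one.
This proves the claim.

Finally, there is a chain map $\sG_g\to C_{g,1}$ that adds a hair at each vertex $w$ with coefficient $\mathrm{val}(w)-2$.
There is also a chain map back, which deletes the hair and gives zero if this leaves a bivalent vertex.
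The composite is multiplication by $2g-2$, so the claim for $n=1$ gives the lemma.
\end{proof}

\subsection{Real homotopy groups}

Let $C^*(Y)$ be the real Sullivan CDGA of a space $Y$.
If $B$ is a cofibrant CDGA and $f:B\to B'$ is a morphism, then there is a natural equivalence
\begin{equation}\label{eq:loop}
\Omega_f\Map(B,B')\simeq\Omega^{\infty+1}\Der_f(B,B'),
\end{equation}
where derivations are graded homologically.
Indeed, $B'\otimes C^*(S^1)$ is equivalent to the trivial square-zero extension $B'\otimes H^*(S^1)$.

For a pointed space $Y$, let $\tilde Y$ be the universal cover of the base component, and let $LY$ be the complex of derived derivations $C^*(\tilde Y)\to\R$.
By~\eqref{eq:loop} there is a natural map $\Omega^2Y\to\Omega^{\infty+2}LY$.
If the groups $\pi_j(Y)$ are finitely generated for $j\ge2$, it induces isomorphisms $\pi_j(Y)\otimes\R\cong H_j(LY)$ for $j\ge2$~\cite{Sul77}.

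We call a map of chain complexes a \textbf{high equivalence} if it is an isomorphism on $H_j$ for all $j\ge2$.
High equivalences are stable under limits, because truncation to degrees at least $2$ is a right adjoint.
On spaces as above, $L$ preserves finite limits up to high equivalence, by the five lemma.

\subsection{Embedding calculus}

Let $M$ be a compact simply connected framed $d$-manifold.
Let $\cO(M)$ be the poset of open subsets containing $\partial M$.
For $O\in\cO(M)$, let $\cD_r(O)$ be the poset of subsets of $O$ that are the disjoint union of an open collar of $\partial M$ and at most $r$ open disks.
Let $\cD(O)=\bigcup_r\cD_r(O)$.

We write $E_M(O)$ for the space of framed embeddings.
A point is an embedding $O\to M$, together with a path from its derivative $O\to\mathrm{GL}_d(\R)$ to the constant map, both standard near $\partial M$.
The inclusion is the base point.
If $V\in\cD(M)$ has $r$ disks, then $E_M(V)$ is equivalent to the simply connected space $\Conf_r(\operatorname{int}M)$.
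At the other extreme, $E_{D^d}(D^d)\simeq\Omega\BDfr(D^d)$.
We define the \textbf{real Taylor approximation} by
\[ T_M(O)\coloneqq\holim_{V\in\cD(O)}LE_M(V). \]
It receives a natural map from $LE_M(O)$, hence maps $\pi_j(E_M(O))\otimes\R\to H_j(T_M(O))$ for $j\ge2$.

Call $O$ \textbf{thin} if it is the interior in $M$ of a submanifold obtained from a collar of $\partial M$ by attaching finitely many handles of index at most $d-3$.
For a contravariant functor $F$ on $\cD(M)$, put $T_rF(O)=\holim_{V\in\cD_r(O)}F(V)$.
We use two results.
\begin{enumerate}[label=(E\arabic*)]
\item If $F$ inverts isotopy equivalences, then $T_rF$ is good and polynomial of degree at most $r$ in the sense of Weiss.
A good functor $F$ on $\cO(M)$ that is polynomial of degree at most $r$ satisfies $F\simeq T_sF$ for all $s\ge r$~\cite{Wei99}.
\item If $O$ is thin, then the connectivity of $E_M(O)\to T_rE_M(O)$ tends to infinity with $r$~\cite{GW99,GK15}.
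\end{enumerate}
The references treat space-valued functors and unframed embeddings.
We get (E1) for chain complexes by applying $\Omega^\infty$ to all shifts.
Framings do not affect (E2), because $\Map(-,\mathrm{GL}_d(\R))$ is polynomial of degree at most $1$.

\begin{lem}\label{lem:thin}
If $O$ is thin, then $\pi_j(E_M(O))$ is finitely generated for $j\ge2$, and $LE_M(O)\to T_M(O)$ is a high equivalence.
\end{lem}

\begin{proof}
Fix $r$.
We show that $T_rE_M(O)$ has finitely generated higher homotopy groups and that $LT_rE_M(O)\to T_rLE_M(O)$ is a high equivalence.
This is clear for $O\in\cD_r(M)$.
If $O\in\cD(M)$ has more than $r$ disks, remove $r+1$ of them.
If $O$ has handles of positive index, remove $r+1$ parallel cocores from a handle of maximal index.
In both cases polynomiality expresses $T_rE_M(O)$ and $T_rLE_M(O)$ as finite limits of values on thin sets with fewer handles of maximal index.
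The assertion follows by induction.
We conclude by (E2), since $T_M(O)=\holim_rT_rLE_M(O)$.
\end{proof}

\subsection{The Lambrechts--Stanley model}

Let $\FM_d$ be the Fulton--MacPherson operad, including its operation of arity zero, and let $\en$ be its cohomology.
The algebra $\en(S)$ is generated by classes $\omega_{uv}$ of degree $d-1$, for $u\neq v\in S$, modulo the Arnold relations.
For a map of finite sets $\phi:S\to S'$ we put $\en(\phi)=\bigotimes_{t\in S'}\en(\phi^{-1}t)$.

Let $A$ be a Poincar\'e duality CDGA of dimension $d$, with orientation $\varepsilon$, volume class $\vol$ and diagonal class $\Delta_A\in A\otimes A$.
Write $\iota_u:A\to A^{\otimes S}$ for the inclusion of a factor.
The Lambrechts--Stanley CDGA is
\[ \GG A(S)=A^{\otimes S}\otimes\en(S)\big/\bigl(\iota_u(a)\omega_{uv}=\iota_v(a)\omega_{uv}\bigr),\qquad d\omega_{uv}=\iota_{uv}(\Delta_A). \]
If $\chi(A)=0$, there are coactions $\phi^\vee:\GG A(S)\to\GG A(S')\otimes\en(\phi)$.
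They send $\iota_u(a)$ to $\iota_{\phi u}(a)\otimes1$.
They send $\omega_{uv}$ to $1\otimes\omega_{uv}$ if $\phi u=\phi v$, and to $\omega_{\phi u,\phi v}\otimes1$ otherwise.

\begin{thrm}[Idrissi~\cite{Idr19}]\label{thm:idrissi}
Let $M$ be a simply connected closed framed smooth manifold of dimension $d\ge4$, with Poincar\'e duality model $A$.
Then the Hopf right comodule $(\GG A,\en)$ is weakly equivalent to the forms on the right module $(\FM_M,\FM_d)$.
\end{thrm}

The usual monomial basis of $\en(S)$ gives two descriptions of $\GG A(S)$~\cite{LS08,Idr19}.
\begin{enumerate}[label=(G\arabic*)]
\item As a graded space, it is the sum over the partitions of $S$ of the tensor products, over the blocks $W$, of $A\otimes\en(W)^{\mathrm{top}}$.
The part of top degree $\en(W)^{\mathrm{top}}$ is spanned by the monomials that are spanning trees of $W$.
\item For $u\in S$, it is a free $\GG A(S\setminus u)$-module on $\iota_u(A)$ and the $\omega_{uv}$, $v\in S\setminus u$.
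\end{enumerate}

\section{The Hopf right comodule models}\label{sec:models}

\subsection{A closed manifold with many handles}\label{sec:X}

Fix an odd integer $N\geq1$ and let
\[ X=\begin{cases}\#^N(S^2\times S^{d-2})&\text{if $d$ is odd,}\\ \#^N(S^2\times S^{d-2})\,\#\,\#^{N+1}(S^3\times S^{d-3})&\text{if $d$ is even.}\end{cases} \]
This manifold is stably parallelizable.
Its Euler characteristic vanishes, and for odd $d$ its mod $2$ semicharacteristic $N+1$ vanishes too.
It is therefore parallelizable~\cite{BK66}.

Let $Q\subset X$ be the union of the $0$-handle and the $2$-handles, so that $Q=\natural^N(S^2\times D^{d-2})$.
The dual handle decomposition of $X\setminus Q$ has handles of index $0$ and $2$, and also of index $3$ and $d-3$ if $d$ is even.
We also embed $Q$ in the interior of $D\coloneqq D^d$ in the standard way.
Then $D\setminus Q$ is obtained from a collar of $\partial D$ by attaching $(d-3)$-handles.
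Thus \emph{both $X\setminus Q$ and $D\setminus Q$ are thin}; this is where we need $d\ge5$.
Since $\pi_2(\mathrm{SO}(d))=0$, we can choose a framing of $X$ that agrees on $Q$ with the standard framing of $D$.
We fix a closed disk $D_0\subset\operatorname{int}Q$ and put $X^\circ=X\setminus D_0$.

The manifold $X$ is formal, so we take $A=H^*(X)=\R\oplus H\oplus\R\vol$ as its model.
We have $H\cdot H\subset\R\vol$.
Let $\bar A=H\oplus\R\vol$.
We choose a basis of $H$ adapted to the connected sum.
It contains classes $a_i\in H^2(X)$ and $b_i\in H^{d-2}(X)$, for $1\le i\le N$, such that
\begin{equation}\label{eq:diag}
\Delta_A=\sum_{i=1}^N\bigl(a_i\otimes b_i+(-1)^db_i\otimes a_i\bigr)+(\text{terms involving neither the }a_i\text{ nor the }b_i).
\end{equation}

\subsection{Removing a disk}

Let $A^\circ=A/\R\vol$, and let $\GG{A^\circ}$ be the quotient of $\GG A$ by the ideal generated by the $\iota_u(\vol)$.
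It is a Hopf right $\en$-comodule, and it satisfies (G1) and (G2).

\begin{lem}\label{lem:puncture}
The map $\GG A\to\GG{A^\circ}$ is a model of the map of right modules induced by $X^\circ\subset X$.
\end{lem}

\begin{proof}
The module of $X^\circ$ is the fiber of $\FM_X(S\sqcup0)\to\FM_X(\{0\})=X$, and it maps to $\FM_X(S)$ by forgetting the point $0$.
By (G2), $\GG A(S\sqcup0)$ is semi-free over $A$.
So by Theorem~\ref{thm:idrissi} and the Eilenberg--Moore theorem, this fiber is modeled by $\mathtt G'(S)=\GG A(S\sqcup0)\otimes_A\R$.
In this algebra $d\omega_{u0}=\pm\iota_u(\vol)$.
Killing these two families of elements gives a comodule map $\mathtt G'\to\GG{A^\circ}$ under $\GG A$.

We show by induction on $\#S$ that it is a quasi-isomorphism.
By (G2), $\mathtt G'(S)$ is semi-free over $\mathtt G'(S\setminus u)$.
Base change along $\mathtt G'(S\setminus u)\to\GG{A^\circ}(S\setminus u)$ is thus a quasi-isomorphism.
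The kernel of the remaining projection to $\GG{A^\circ}(S)$ is free on $\omega_{u0}$ and $\iota_u(\vol)$, so it is acyclic.
\end{proof}

\subsection{A resolution by labeled graphs}

Let $R=\Sym(\bar A)$, with zero differential.
Let $\rho:R\to A$ be the evident algebra map, let $s:A=\R\oplus\bar A\to R$ be its linear section, and let $\Delta_R=(s\otimes s)\Delta_A$.

Let $\Bt$ be the comodule $\operatorname{Tw}\mathtt{Gra}^{\circlearrowleft}_R$ of~\cite[Section~3.4]{Idr19}, which is defined for any $R$ with a symmetric cocycle.
The CDGA $\Bt(S)$ is spanned by graphs with a set $S$ of external vertices, of degree $0$, and any number of unnumbered internal vertices.
All vertices carry labels in $R$, and the product glues graphs along $S$.
The differential has two parts.
One \emph{contracts} an edge that is not a loop and has an internal endpoint, multiplying the labels.
The other \emph{splits} an edge, that is, deletes it and multiplies the labels of its endpoints by $\Delta_R$.
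We push the coaction forward to $\en$, along the map that kills loops and internal vertices.

We can describe $\Bt$ by generators.
For $h\ge0$, let $\cX_h$ be spanned by the connected graphs on labeled internal vertices, with $h$ numbered hairs.
We include two kinds of \emph{vertex-free} elements: a bare edge in $\cX_2$, and a copy of $\bar A$ in $\cX_1$.
Attaching the hairs of $x\in\cX_h$ to $S$ along $\alpha\in S^h$ gives an element $(x,\alpha)\in\Bt(S)$.
The vertex-free elements give the edges $e_{uv}$, with $u=v$ allowed, and the labels $\iota_u(a)$.
Then $\Bt(S)$ is the free graded commutative algebra on
\begin{equation}\label{eq:generators}
\bigoplus_{h\ge0}\cX_h\otimes_{\Sigma_h}\R[S^h].
\end{equation}
The coaction on generators is
\begin{equation}\label{eq:coaction}
\phi^\vee(x,\alpha)=(x,\phi\alpha)\otimes1,
\end{equation}
except that $\phi^\vee(e_{uv})$ has the extra term $1\otimes\omega_{uv}$ when $u\ne v$ and $\phi u=\phi v$.

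Let $Z:\Bt(\varnothing)\to\R$ send an isolated vertex labeled by $x$ to $\varepsilon\rho(x)$, and send all other connected graphs to zero.
It is a chain map, by the defining property of $\Delta_A$ and because $\chi(X)=0$.
We put $\BB=\Bt\otimes_{\Bt(\varnothing)}\R$.
The CDGA $\BB(S)$ is free on the generators with $h\ge1$.
It is cofibrant because the differential lowers the number of edges.

We will often use the following consequence of Poincar\'e duality, whose signs are as in~\cite[Section~4.1]{Idr19}.
\begin{enumerate}[label=(U)]
\item Let an internal vertex with label $x$ have a single half-edge.
Contract its edge, or split the edge and evaluate the vertex with $Z$.
The sum of these two terms multiplies the label of the neighbor by $\pm(x-s\rho(x))$.
\end{enumerate}

Define $f:\BB\to\GG A$ by $\iota_u(x)\mapsto\iota_u(\rho x)$, $e_{uv}\mapsto\omega_{uv}$ and $e_{uu}\mapsto0$, and by zero on the other generators.

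\begin{prop}\label{prop:resolution}
The map $f$ is a quasi-isomorphism of Hopf right comodules.
\end{prop}

\begin{proof}
Compatibility with the coaction follows from~\eqref{eq:coaction}.
We have $f(de_{uu})=\chi(X)\iota_u(\vol)=0$.
Now take a generator with internal vertices.
Its differential has terms without internal vertices only if it has exactly one internal vertex $w$.
If $w$ carries a loop, then so does each such term, and $f$ or $Z$ kills it.
Otherwise the terms cancel in $\GG A$.
They cancel by (U) if $w$ has one edge, by the relation $\iota_u(a)\omega_{uv}=\iota_v(a)\omega_{uv}$ if it has two, and by the Arnold relations if it has more.
So $f$ is a chain map.

We argue by induction on $\#S$, the empty set being clear.
Fix $u\in S$.
Let $\BB^u\subset\BB(S)$ be the free $\BB(S\setminus u)$-module on $\iota_u(sA)$ and the $e_{uv}$ with $v\neq u$.
It is a subcomplex, and $\BB^u\to\GG A(S)$ is a quasi-isomorphism by (G2) and induction.
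It remains to show that $H(\BB^u)\to H(\BB(S))$ is onto.

For a graph $\Gamma$, let $\kappa(\Gamma)$ be obtained by turning $u$ into an internal vertex $w$, and joining $w$ by an edge to a new external vertex $u$ labeled by $1$.
The terms of $d\kappa(\Gamma)$ cancel those of $\kappa(d\Gamma)$, with three exceptions.
Contracting the new edge gives $\Gamma$.
Splitting the new edge leaves $u$ isolated, with a label in $sA$.
Contracting an edge from $w$ to another external vertex $v$ gives $e_{uv}$ times an element of $\BB(S\setminus u)$.
The last two kinds of terms lie in $\BB^u$.
Hence the identity of $\BB(S)$ is homotopic to a map with values in $\BB^u$.
\end{proof}

\section{Hairy graph complexes}\label{sec:hairy}

\subsection{Biderivations}

In this section $A'$ is either $A$ or $A^\circ$.
We also write $f$ for the maps from $\Bt$ and $\BB$ to $\GG{A'}$.
A \textbf{biderivation} $\Bt\to\GG{A'}$ is a family of derivations along $f$, one for each $S$, that commutes with all the coactions.
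Biderivations form a chain complex $\cH^+(A')$.
Those that vanish on $\cX_0$ form a subcomplex $\cH(A')$, which is the complex of biderivations $\BB\to\GG{A'}$.

\begin{lem}\label{lem:bider}
Evaluation on the generators $(x,\mathrm{id})$ identifies the graded space $\cH^+(A')$ with $\prod_{h\ge0}\Hom_{\Sigma_h}(\cX_h,A'^{\otimes h})$.
\end{lem}

\begin{proof}
A derivation kills the unit, so the extra term in $\phi^\vee(e_{uv})$ plays no role.
By~\eqref{eq:coaction}, each element of the product defines a biderivation.

Conversely, let $y\in\GG{A'}(S)$ be the value of a biderivation on a generator.
Then $\phi^\vee(y)\in\GG{A'}(S')\otimes1$ for all $\phi$.
We must show that $y\in A'^{\otimes S}$.
If not, choose a block $W$ of maximal size among the partitions occurring in $y$ under (G1), so that $\#W\ge2$.
Let $\phi$ collapse $W$, and take the component of $\phi^\vee(y)$ along $\en(W)^{\mathrm{top}}$.
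By maximality, only the partitions having $W$ as a block contribute to it, and on these summands the map is injective.
This is a contradiction.
\end{proof}

Thus $\cH^+(A')$ is the dual of a cochain complex
\[ \sK^+(A')=\bigoplus_{h\ge0}\cX_h\otimes_{\Sigma_h}(A'^*)^{\otimes h} \]
of connected labeled graphs whose hairs are labeled by linear forms on $A'$.
The graphs without hairs form a subcomplex $\sV$, which does not depend on $A'$.
The quotient $\sK(A')=\sK^+(A')/\sV$ has dual $\cH(A')$.
The vertex-free elements also form a subcomplex.
We write $\bar\sK^+(A')$ and $\bar\sK(A')$ for the quotients by it.

The differential is obtained by taking the differential of a generator in $\Bt$ and applying $f$ to all the factors but one.
By Lemma~\ref{lem:bider} we may compute modulo the $\omega_{uv}$.
Then $f$ kills all generators except the labels $\iota_u(a)$ and the isolated internal vertices.
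So the differential of $\bar\sK^+(A')$ has the following terms.
\begin{enumerate}[label=(\alph*)]
\item Contract an edge between two distinct vertices.
\item Split an edge that is not a hair.
If this disconnects the graph, then one of the two pieces must be an isolated vertex without hairs, and it is evaluated by $Z$.
\item Split a hair labeled by $\lambda$.
This removes the hair and multiplies the label of its vertex by $\lambda^\sharp\coloneqq(\lambda\otimes s)(\Delta_A)$.
\item Contract a hair.
This removes a vertex, and every resulting graph still has a hair.
\end{enumerate}
We have $\varepsilon^\sharp=\pm1$, and $\lambda\mapsto\lambda^\sharp$ restricts to an isomorphism $(A^\circ)^*\to\bar A$.

\subsection{The classes supported in a disk}

\begin{lem}\label{lem:koszul}
The complex $\bar\sK^+(A)$ is acyclic.
Killing all graphs with a hair or with a label of positive degree defines a quasi-isomorphism $p:\bar\sK^+(A^\circ)\to\sU$.
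\end{lem}

\begin{proof}
In $\bar\sK^+(A^\circ)$, the graphs with a hair or a label of positive degree span a subcomplex.
For (c) this is because $\lambda^\sharp\in\bar A$.
For (b), it is because $s\rho$ preserves degrees.
The quotient is $\sU$ by (U).

Filter the complexes by the number of vertices plus the number of edges that are not hairs.
Only (c) survives in the associated graded complex.
The latter is a sum over connected unlabeled graphs $\Gamma$.
Up to a shift and a sign representation, each summand consists of the $\operatorname{Aut}(\Gamma)$-coinvariants of a tensor product with one factor for each vertex.
This factor is the Koszul complex of $\lambda\mapsto\lambda^\sharp$ from $A'^*$ to $R=\Sym(\bar A)$.
For $A'=A$ it is acyclic, because $\varepsilon^\sharp=\pm1$.
For $A'=A^\circ$ it is a resolution of $\R$.
The filtration is exhaustive and bounded below, so the lemma follows.
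\end{proof}

Let $\mathcal F$ be the kernel of the surjection $\cH(A)\to\cH(A^\circ)$.

\begin{prop}\label{prop:fiber}
For $j\ge1$ there is an isomorphism $H_j(\mathcal F)\cong H_{j+1}(\GC_d)$.
If the projection $\sV\to\sG$ is zero on $H^{j+1}$, then $H_j(\mathcal F)\to H_j(\cH(A))$ is zero.
\end{prop}

\begin{proof}
The complex $\mathcal F$ is dual to $\sK(A)/\sK(A^\circ)$, which is spanned by the graphs with a hair labeled by $\varepsilon$.
Such a hair lowers the degree by $d$, so the vertex-free part lies in degrees at most $0$.
For $j\geq1$ we may therefore pass to
\[ \bar\sK(A)/\bar\sK(A^\circ)=\bar\sK^+(A)/\bar\sK^+(A^\circ). \]
By Lemma~\ref{lem:koszul}, the connecting map identifies the $j$th cohomology of this complex with $H^{j+1}(\bar\sK^+(A^\circ))\cong H^{j+1}(\sU)\cong H^{j+1}(\sG)$.

The inclusion $\sV\subset\bar\sK^+(A^\circ)$ gives a map between two short exact sequences with middle term $\bar\sK^+(A)$.
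By naturality of connecting maps, the dual of $H_j(\mathcal F)\to H_j(\cH(A))$ is the composite
\[ H^j(\sK(A))\to H^j(\bar\sK(A))\to H^{j+1}(\sV)\to H^{j+1}(\sG).\qedhere \]
\end{proof}

\subsection{The vanishing result}\label{sec:vanishing}

\begin{prop}\label{prop:vanishing}
If $k\le N$, then the projection $H^k(\sV)\to H^k(\sG)$ is zero.
\end{prop}

\begin{proof}
Only loop orders $g\le N$ occur in $H^k(\sG)$.
Fix such a $g$.
We will factor $\sV\to\sG_g$ through a complex whose cohomology lies above the range allowed by Lemma~\ref{lem:bound}.

Write labels as monomials in the chosen basis of $\bar A$, and call their factors \emph{decorations}.
We now count decorations in the valence of a vertex.
Let $J\subset\sV$ be spanned by the graphs that have a decoration $\vol$ or a vertex of valence at most $2$.
We claim that $J$ is a subcomplex.
Note that $s\rho(x)=x$ if the monomial $x$ has at most one factor, and that $s\rho(x)\in\R\vol$ otherwise.
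Hence no term of the differential removes all the decorations $\vol$.
Now let $w$ be a vertex of valence at most $2$.
Splitting an edge does not raise its valence, so we only need to consider the terms in which $w$ disappears.
If $w$ has two edges, their two contractions cancel.
If it has one edge, the terms cancel by (U).
This proves the claim.
In $\sV/J$, the differential contracts edges and splits non-separating edges, using the part of $\Delta_A$ that lies in $H\otimes H$.

Let $\sE_g$ be spanned by the connected graphs of loop order $g$, with at least trivalent vertices and with two kinds of edges.
\emph{Solid} edges $e_{vw}$ are as before.
\emph{Dashed} edges $t_{vw}$ have degree $d$ and satisfy $t_{wv}=(-1)^dt_{vw}$.
We require the solid edges to connect all the vertices.
The differential contracts a solid edge, or turns a solid edge into a dashed one if the solid edges still connect the vertices.
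Killing dashed edges gives a chain map $\sE_g\to\sG_g$.

We define $q:\sV/J\to\sE_g$ as follows.
Suppose that, for some $I\subset\{1,\dots,N\}$, the decorations of a graph are the $a_i$ and $b_i$ with $i\in I$, each occurring once.
Suppose also that its loop order is $g-\#I$.
Then we replace each product $\iota_v(a_i)\iota_w(b_i)$ by $t_{vw}$, and we divide by $c_{\#I}$, where
\[ c_m=2^mN(N-1)\cdots(N-m+1). \]
All other graphs are sent to zero.
The differential only adds decorations in dual pairs, lowering the loop order by one each time, so these other graphs span a subcomplex.
By~\eqref{eq:diag}, splitting $e_{vw}$ produces $2(N-\#I)$ terms that are not killed by $q$, and each of them gives $t_{vw}$.
Here $\#I<g\le N$.
Since $c_{m+1}=2(N-m)c_m$, the map $q$ is a chain map.
The composite $\sV\to\sE_g\to\sG_g$ is the projection.

Filter $\sE_g$ by the number of vertices.
In the associated graded complex, a graph $\Gamma$ contributes the coinvariants of a complex indexed by the sets of edges whose removal leaves $\Gamma$ connected.
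These are the independent sets of the cographic matroid of $\Gamma$, which has rank $g$, and the complex is the augmented cochain complex of its independence complex.
The independence complex of a matroid is shellable~\cite{Bjo92}, so its reduced cohomology lies in the top dimension.
Thus only graphs with $g$ dashed edges contribute.
Since $v\le2g-2$, they have degree at least
\[ (d-1)(g-1)-(2g-2)+g=(d-1)(g-1)-g+2. \]
So $\sE_g$ has no cohomology below this degree, while $\sG_g$ has none in this degree or above by Lemma~\ref{lem:bound}.
\end{proof}

\section{From graphs to diffeomorphisms via embedding calculus}\label{sec:proof}

\subsection{Biderivations compute the Taylor approximation}

\begin{prop}\label{prop:taylor}
The maps $T_X(X)\to T_X(X^\circ)$ and $\cH(A)\to\cH(A^\circ)$ become equivalent after applying $\Omega^{\infty+1}$.
\end{prop}

\begin{proof}
Let $(O,A')$ be $(X,A)$ or $(X^\circ,A^\circ)$.
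All the constructions below are natural for the inclusion $X^\circ\subset X$.

Let $\mathcal P$ be the topological category of finite disjoint unions of framed $d$-disks and framed embeddings.
A framed manifold $O$ defines a presheaf $\mathtt E_O$ on $\mathcal P$.
Presheaves on $\mathcal P$ are right modules over the little disks operad, and $\mathtt E_X$ corresponds to $\FM_X$~\cite{Tur13}.
For a finite subset of $O$, the elements of $\cD(O)$ containing it form a cofiltered poset.
The Seifert--van Kampen theorem~\cite[Theorem~A.3.1]{Lur17} therefore gives
\begin{equation}\label{eq:descent}
\mathtt E_O\simeq\hocolim_{V\in\cD(O)}\mathtt E_V,\qquad O^h\simeq\hocolim_{V\in\cD(O)}V^h .
\end{equation}
Let $Y$ be the presheaf $\Map(C^*(\mathtt E_X(-)),\R)$.
The presheaves $\mathtt E_V$ are representable, so $\Map(\mathtt E_O,Y)\simeq\holim_VY(V)$.
By~\eqref{eq:loop}, the loop space of this space at the inclusion is $\Omega^{\infty+1}T_X(O)$.

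We can also compute it with the bar resolution of $\mathtt E_O$.
For a chain $\sigma=(S_0\xrightarrow{\phi_1}\cdots\xrightarrow{\phi_n}S_n)$ in a skeleton of finite sets, put
\[ \mathtt E_{O,\sigma}=\mathtt E_O(S_n)\times\FM_d(\phi_n)\times\dots\times\FM_d(\phi_1),\qquad
\GG{A',\sigma}=\GG{A'}(S_n)\otimes\en(\phi_n)\otimes\dots\otimes\en(\phi_1), \]
where $\FM_d(\phi)=\prod_t\FM_d(\phi^{-1}t)$.
Then
\[ \Map(\mathtt E_O,Y)\simeq\Tot\prod_\sigma\Map\bigl(C^*(\mathtt E_X(S_0)),C^*(\mathtt E_{O,\sigma})\bigr). \]
By the K\"unneth theorem, the right-hand side is a mapping space of right modules over an operad in the opposite of the $\infty$-category of CDGAs.
It is thus invariant under weak equivalences of Hopf comodules.
We apply Theorem~\ref{thm:idrissi}, Lemma~\ref{lem:puncture}, Proposition~\ref{prop:resolution} and~\eqref{eq:loop}.
We find that $\Omega^{\infty+1}T_X(O)\simeq\Omega^{\infty+1}\mathrm{Def}(A')$, where
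\[ \mathrm{Def}(A')=\Tot\prod_\sigma\Der_f\bigl(\BB(S_0),\GG{A',\sigma}\bigr). \]

The biderivations form the equalizer of the first two cofaces, so we have a chain map $\cH(A')\to\mathrm{Def}(A')$.
It remains to show that it is a quasi-isomorphism.
A derivation is determined by its values on the generators~\eqref{eq:generators}.
We filter both complexes by the number $m$ of edges of the generator, hairs included; the labels $\iota_u(a)$ have $m=0$.
These filtrations are complete.
The differential of $\BB$ lowers $m$, so it disappears from the associated graded complexes.
By~\eqref{eq:coaction}, the cofaces preserve $m$, and they act on generators only through the functors $S\mapsto S^h$.
Let $\cX_{h,m}\subset\cX_h$ be the part with $m$ edges.
The $m$th graded map is the product over $h\ge1$ of the functors $\Hom_{\Sigma_h}(\cX_{h,m},-)$ applied to
\begin{equation}\label{eq:comparison}
A'^{\otimes h}\longrightarrow\Tot\prod_\sigma\Hom\bigl(\R[S_0^h],\GG{A',\sigma}\bigr).
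\end{equation}

The target of~\eqref{eq:comparison} computes the cohomology of the bar construction $\mathrm{Bar}(\mathtt E_O,\mathcal P,(-)^h)$.
The inclusions $A'^{\otimes S}\to\GG{A'}(S)$ are products of the coactions of the injections $\{u\}\to S$, so they model the projections $\mathtt E_O(S)\to O^S$.
Hence~\eqref{eq:comparison} models the evaluation map
\[ \mathrm{Bar}(\mathtt E_O,\mathcal P,(-)^h)\longrightarrow O^h. \]
If we replace $O$ by some $V\in\cD(O)$, this map becomes the equivalence $(\pi_0V)^h\simeq V^h$.
It is therefore an equivalence for $O$, by~\eqref{eq:descent}.
So~\eqref{eq:comparison} is a quasi-isomorphism, which completes the proof.
\end{proof}

\subsection{Isotopy extension}

The next statement is a version with real coefficients of the theorem of Knudsen--Kupers~\cite{KnK24}.
Let $M\subset\operatorname{int}M'$ be compact simply connected $d$-manifolds with compatible framings, and suppose that $P=M'\setminus M$ is thin.
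For $O\in\cO(M)$, put
\[ \Phi(O)=\fib\bigl(T_{M'}(O\cup P)\to T_{M'}(P)\bigr). \]
Extending embeddings by the identity gives a natural map $LE_M(O)\to\Phi(O)$.

\begin{prop}\label{prop:extension}
There is a natural zigzag of high equivalences between $T_M(O)$ and $\Phi(O)$, compatible with the maps from $LE_M(O)$.
\end{prop}

\begin{proof}
The zigzag is
\[ T_M(O)=\holim_{V\in\cD(O)}LE_M(V)\longrightarrow\holim_{V\in\cD(O)}\Phi(V)\longleftarrow\Phi(O). \]
By the isotopy extension theorem, $E_M(V)\to E_{M'}(V\cup P)\to E_{M'}(P)$ is a fiber sequence.
Both $V\cup P$ and $P$ are thin.
So $LE_M(V)\to\Phi(V)$ is a high equivalence by Lemma~\ref{lem:thin}, and hence so is the left map.

For each $r$, the functor $O\mapsto T_rLE_{M'}(O\cup P)$ on $\cO(M)$ is good and polynomial of degree at most $r$.
So is the constant functor $T_rLE_{M'}(P)$.
By (E1), each of them agrees with the limit of its values on $\cD(O)$.
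Taking fibers and the limit over $r$ shows that the right map is an equivalence.
\end{proof}

\subsection{The comparison map is surjective}

\begin{thrm}[Precise version of Theorem~\ref{thm:intro}]\label{thm:main}
Let $d\ge5$, $j\ge2$ and $D=D^d$.
Then $H_j(T_D(D))\cong H_{j+1}(\GC_d)$, and the comparison map
\[ \pi_{j+1}\bigl(\BDfr(D)\bigr)\otimes\R=\pi_j(E_D(D))\otimes\R\longrightarrow H_j(T_D(D)) \]
is surjective.
\end{thrm}

\begin{proof}
Choose an odd integer $N\ge j+1$.
Let $D_0\subset Q$, $Q\subset X$ and $Q\subset D$ be as in Section~\ref{sec:X}.
For $M\in\{Q,X,D\}$, put
\[ F_M=\fib\bigl(T_M(M)\to T_M(M\setminus D_0)\bigr). \]
We apply Proposition~\ref{prop:extension} to $Q\subset M'$, for $M'=X$ and $M'=D$, with $O=Q$ and with $O=Q\setminus D_0$.
This gives a commutative diagram
\[ \begin{array}{ccccc}
H_j(F_X)&\xleftarrow{\ \cong\ }&H_j(F_Q)&\xrightarrow{\ \cong\ }&H_j(F_D)\\
\big\downarrow&&\big\downarrow&&\big\downarrow\\
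H_j(T_X(X))&\longleftarrow&H_j(T_Q(Q))&\longrightarrow&H_j(T_D(D)).
\end{array} \]
The top maps are isomorphisms because the two fibers $\Phi(Q)$ and $\Phi(Q\setminus D_0)$ are taken over the same complex $T_{M'}(M'\setminus Q)$.
The bottom maps are compatible with extending diffeomorphisms by the identity.

The set $D\setminus D_0$ is an open collar of $\partial D$, so $T_D(D\setminus D_0)\simeq0$.
The right vertical map is thus an isomorphism.
By Propositions~\ref{prop:taylor} and~\ref{prop:fiber}, $H_j(F_X)\cong H_j(\mathcal F)\cong H_{j+1}(\GC_d)$.
This proves the first assertion.
By Proposition~\ref{prop:vanishing}, the left vertical map is zero.

Now let $y\in H_j(T_D(D))$.
Lift it to $H_j(F_Q)$, and let $y'\in H_j(T_Q(Q))$ be the image of this lift.
Then $y'$ maps to $y$ on the right and to zero on the left.
Put $P=X\setminus Q$.
Isotopy extension and Proposition~\ref{prop:extension} give a map of exact sequences
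\[ \begin{array}{ccccc}
\pi_{j+1}(E_X(P))\otimes\R&\longrightarrow&\pi_j(E_Q(Q))\otimes\R&\longrightarrow&\pi_j(E_X(X))\otimes\R\\
\big\downarrow&&\big\downarrow&&\big\downarrow\\
H_{j+1}(T_X(P))&\longrightarrow&H_j(T_Q(Q))&\longrightarrow&H_j(T_X(X)).
\end{array} \]
Here the left vertical map is an isomorphism by Lemma~\ref{lem:thin}, since $P$ is thin.
It follows that $y'$ is the image of an element of $\pi_j(E_Q(Q))\otimes\R$.
Extending this element by the identity on $D\setminus Q$ gives an element of $\pi_j(E_D(D))\otimes\R$ that maps to $y$.
\end{proof}

\section{Homotopy groups of diffeomorphism groups}\label{sec:applications}

Let $\mathrm{Top}(d)$ be the group of homeomorphisms of $\R^d$.

\begin{coro}\label{cor:bound}
Let $d\ge5$.
Then $\dim\pi_{k+d}(\mathrm{Top}(d))\otimes\Q\ge\dim H_k(\GC_d)$ for $k\ge3$, and
\[ \dim\pi_k(B\Diff_\partial(D^d))\otimes\Q\ \ge\ \dim H_k(\GC_d)\qquad\text{for }k\ge d-2. \]
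\end{coro}

\begin{proof}
Morlet's theorem identifies the base component of $\BDfr(D^d)$ with that of $\Omega^d\mathrm{Top}(d)$~\cite{BL74}.
This gives the first bound.
For the second, the fiber of $\BDfr(D^d)\to B\Diff_\partial(D^d)$ is $\Omega^d\mathrm{SO}(d)$.
The rational homotopy groups of $\mathrm{SO}(d)$ vanish above degree $2d-3$.
So forgetting the framing is rationally injective on $\pi_k$ for $k\ge d-2$.
\end{proof}

The complex $\sG_g$ depends on $d$ only through its parity and a degree shift.
Known results on graph homology therefore apply to all dimensions of a given parity at once.

\begin{coro}\label{cor:growth}
Let $d\ge6$ be even.
\begin{enumerate}
\item For $g\ge3$, the dimension of $\pi_{g(d-2)-d}(B\Diff_\partial(D^d))\otimes\Q$ is at least that of the weight $g$ part of the free Lie algebra on generators of weights $3,5,7,\dots$.
\item The sum $\sum_{2\le k\le K}\dim\pi_k(B\Diff_\partial(D^d))\otimes\Q$ grows faster than any exponential function of $K$.
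\end{enumerate}
\end{coro}

\begin{proof}
Willwacher~\cite{Wil15} identified the homology of even graphs with loop order $g$ and $g+1$ vertices with the weight $g$ part of the Grothendieck--Teichm\"uller Lie algebra.
These graphs have degree $g(d-2)-d$.
By Brown's theorem~\cite{Bro12}, this Lie algebra contains the free Lie algebra of the statement.
This proves (1).

Borinsky~\cite{Bor24} proved that the total dimension of $H(\sG_g)$ grows super-exponentially with $g$.
The complex $\sG_g$ lies in degrees between $(d-3)(g-1)$ and $(d-1)(g-1)$, so (2) follows.
\end{proof}

\section{Outlook: configuration space integrals and dimension four}\label{sec:outlook}

The comparison map in Theorem~\ref{thm:main} is canonical.
However, our identification of its target with graph homology uses the manifold $X$ and a zigzag of models.
We have not compared it with the classes that Kontsevich defines by integration.

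\begin{conj}
The surjection of Theorem~\ref{thm:intro} agrees with Kontsevich's configuration space integrals, up to an automorphism of $H_k(\GC_d)$.
\end{conj}

By Theorem~\ref{thm:intro}, this would imply that every nonzero graph cohomology class of degree at least $3$ gives a nonzero characteristic class when $d\ge5$.
Our method also gives no upper bound on the homotopy groups.
The comparison map is not injective in general, as the classes of Farrell--Hsiang show.

Finally, the proof does not extend to $d=4$.
Theorem~\ref{thm:idrissi} holds there, but the complement of a thin subset of a closed simply connected $4$-manifold carries all of its intersection form.
It cannot embed in a disk unless that form is zero.
Whether graph homology beyond the trivalent part is realized by $\Diff_\partial(D^4)$ is not decided by our argument.

\begin{thebibliography}{FNW23}
\small
\bibitem[Bj\"o92]{Bjo92} A.~Bj\"orner, The homology and shellability of matroids and geometric lattices, in \emph{Matroid Applications}, Cambridge Univ. Press, 1992.
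\bibitem[Bor24]{Bor24} M.~Borinsky, On the Euler characteristic of the commutative graph complex and the top weight cohomology of the moduli space of curves, arXiv:2405.04190.
\bibitem[BoW26]{BoW26} B.~Botvinnik, T.~Watanabe, Brunnian links and Kontsevich graph complex I, arXiv:2601.08200.
\bibitem[BK66]{BK66} G.~Bredon, A.~Kosinski, Vector fields on $\pi$-manifolds, \emph{Ann. of Math.} 84 (1966).
\bibitem[Bro12]{Bro12} F.~Brown, Mixed Tate motives over $\mathbb Z$, \emph{Ann. of Math.} 175 (2012).
\bibitem[BL74]{BL74} D.~Burghelea, R.~Lashof, The homotopy type of the space of diffeomorphisms I, \emph{Trans. Amer. Math. Soc.} 196 (1974).
\bibitem[CW23]{CW23} R.~Campos, T.~Willwacher, A model for configuration spaces of points, \emph{Algebr. Geom. Topol.} 23 (2023).
\bibitem[FH78]{FH78} F.~T.~Farrell, W.~C.~Hsiang, On the rational homotopy groups of the diffeomorphism groups of discs, spheres and aspherical manifolds, \emph{Proc. Sympos. Pure Math.} 32 (1978).
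\bibitem[FNW23]{FNW23} M.~Felder, F.~Naef, T.~Willwacher, Stable cohomology of graph complexes, \emph{Selecta Math.} 29 (2023).
\bibitem[FTW17]{FTW17} B.~Fresse, V.~Turchin, T.~Willwacher, The rational homotopy of mapping spaces of $E_n$ operads, arXiv:1703.06123.
\bibitem[FTW20]{FTW20} B.~Fresse, V.~Turchin, T.~Willwacher, On the rational homotopy type of embedding spaces of manifolds in $\R^n$, arXiv:2008.08146.
\bibitem[GK15]{GK15} T.~Goodwillie, J.~Klein, Multiple disjunction for spaces of smooth embeddings, \emph{J. Topol.} 8 (2015).
\bibitem[GW99]{GW99} T.~Goodwillie, M.~Weiss, Embeddings from the point of view of immersion theory II, \emph{Geom. Topol.} 3 (1999).
\bibitem[Idr19]{Idr19} N.~Idrissi, The Lambrechts--Stanley model of configuration spaces, \emph{Invent. Math.} 216 (2019).
\bibitem[KnK24]{KnK24} B.~Knudsen, A.~Kupers, Embedding calculus and smooth structures, \emph{Geom. Topol.} 28 (2024).
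\bibitem[Kon94]{Kon94} M.~Kontsevich, Feynman diagrams and low-dimensional topology, in \emph{First European Congress of Mathematics II}, Birkh\"auser, 1994.
\bibitem[KrK24]{KrK24} M.~Krannich, A.~Kupers, The Disc-structure space, \emph{Forum Math. Pi} 12 (2024).
\bibitem[KrR21]{KrR21} M.~Krannich, O.~Randal-Williams, Diffeomorphisms of discs and the second Weiss derivative, arXiv:2109.03500.
\bibitem[KuR25]{KuR25} A.~Kupers, O.~Randal-Williams, On diffeomorphisms of even-dimensional discs, \emph{J. Amer. Math. Soc.} 38 (2025).
\bibitem[LS08]{LS08} P.~Lambrechts, D.~Stanley, A remarkable DGmodule model for configuration spaces, \emph{Algebr. Geom. Topol.} 8 (2008).
\bibitem[Lur17]{Lur17} J.~Lurie, \emph{Higher Algebra}, 2017.
\bibitem[RW23]{RW23} O.~Randal-Williams, Diffeomorphisms of discs, in \emph{Proceedings of the ICM 2022}, EMS Press, 2023.
\bibitem[Sul77]{Sul77} D.~Sullivan, Infinitesimal computations in topology, \emph{Publ. Math. IH\'ES} 47 (1977).
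\bibitem[Tur13]{Tur13} V.~Turchin, Context-free manifold calculus and the Fulton--MacPherson operad, \emph{Algebr. Geom. Topol.} 13 (2013).
\bibitem[Wat09]{Wat09} T.~Watanabe, On Kontsevich's characteristic classes for higher-dimensional sphere bundles II, \emph{J. Topol.} 2 (2009).
\bibitem[Wat18]{Wat18} T.~Watanabe, Some exotic nontrivial elements of the rational homotopy groups of $\Diff(S^4)$, arXiv:1812.02448, and its addendum.
\bibitem[Wei99]{Wei99} M.~Weiss, Embeddings from the point of view of immersion theory I, \emph{Geom. Topol.} 3 (1999).
\bibitem[Wei21]{Wei21} M.~Weiss, Rational Pontryagin classes of Euclidean fiber bundles, \emph{Geom. Topol.} 25 (2021).
\bibitem[Wil15]{Wil15} T.~Willwacher, M.~Kontsevich's graph complex and the Grothendieck--Teichm\"uller Lie algebra, \emph{Invent. Math.} 200 (2015).
\bibitem[Wil23]{Wil23} T.~Willwacher, Models for configuration spaces of points via obstruction theory I, arXiv:2302.07369.
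\end{thebibliography}

\appendix
\small
\section{Glossary of notation}

\noindent\textbf{Manifolds and embeddings}
\begin{itemize}[nosep]
\item[] $X$, $X^\circ$, $Q$, $D$, $D_0$: the manifolds of Section~\ref{sec:X}
\item[] $E_M(O)$: framed embeddings of an open subset $O$ in $M$
\item[] $LY$: complex computing the real homotopy groups of $Y$
\item[] $T_M(O)$: real Taylor approximation of $E_M(O)$
\end{itemize}

\noindent\textbf{Models}
\begin{itemize}[nosep]
\item[] $\GG A$, $\GG{A^\circ}$: Lambrechts--Stanley models of $X$ and $X^\circ$
\item[] $\BB$, $\Bt$: resolution of $\GG A$ by labeled graphs, and its version with internal components
\item[] $\cH(A')$, $\cH^+(A')$: biderivations from $\BB$ and from $\Bt$ to $\GG{A'}$
\end{itemize}

\noindent\textbf{Graph complexes}
\begin{itemize}[nosep]
\item[] $\sG$, $\sU$: connected graphs, at least trivalent or of any valence
\item[] $\sK(A')$, $\sK^+(A')$: hairy graph complexes with duals $\cH(A')$ and $\cH^+(A')$
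\item[] $\sV$: connected labeled graphs without hairs
\item[] $\sE_g$: graphs with solid and dashed edges
\end{itemize}

\end{document}
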